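\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title{Real loci and smooth projective schemes over the integers}
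\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real points of projective varieties over $\BQ$ with good reduction at every prime. (a) We prove that every nonempty finite simplicial complex is a homotopy retract of such a real locus, with the same set of connected components. In particular the real locus can be disconnected. (b) We deduce that a smooth projective $\BZ$-scheme can have Zariski dense integral points and be rational over every $\BQ_p$, and yet fail to be stably rational over $\BQ$. (c) We show that a counterexample to the Hasse principle for smooth projective $\BZ$-schemes would follow from a single Brauer class, on an everywhere locally soluble one, which is nonzero at some real point. We do not decide whether such a class exists.

The main tool is a method for imposing real inequalities without creating a prime of bad reduction. It uses the $E_8$ lattice and logarithmic differentials.
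\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Good reduction at every prime is a severe condition on a projective variety over $\BQ$, and describing the varieties which satisfy it is an old problem; see \cite{Mazur}. Minkowski's theorem excludes nontrivial connected finite \'etale covers of $\Spec\BZ$. Abrashkin and Fontaine excluded nonzero abelian varieties, and more generally proved that $h^{i,j}=0$ for $i\neq j$ and $i+j\leq 3$ \cite{Ab,Fo1,Fo2}. Schr\"oer excluded Enriques surfaces \cite{Sch}.

These are restrictions on the complex variety. In this paper we ask what good reduction imposes on the real points. The most basic form of the question is whether the real locus has to be connected when it is nonempty. We show that it does not, and that in fact every finite homotopy type occurs in it as a retract.

\subsection{Real loci}

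A \emph{smooth projective $\BZ$-scheme} will always have nonempty geometrically connected fibers. For such a scheme $X$ we have $X(\BZ)=X(\BQ)$, and $X(\BR)$ is a compact manifold, possibly empty.

\begin{thm}[Universality]\label{thm1}
Let $K$ be a nonempty finite simplicial complex. There is a smooth projective $\BZ$-scheme $X$ with the following properties.
\begin{enumerate}
\item[(a)] There are continuous maps
\[
|K|\xrightarrow{~\sigma~}X(\BR)\xrightarrow{~r~}|K|
\]
which are bijective on connected components, and $r\circ\sigma$ is homotopic to the identity.
\item[(b)] The set $X(\BZ)$ is dense in $X(\BR)$.
\item[(c)] For every prime $p$, the varieties $X_{\BQ_p}$ and $X_{\BF_p}$ are rational over $\BQ_p$ and $\BF_p$ respectively.
\end{enumerate}
\end{thm}

Thus $X(\BR)$ can have any positive number of components, and any finitely presented group can be a retract of its fundamental group. The statement on components has arithmetic consequences. Write $A_0$ for the Chow group of zero-cycles of degree zero.

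\begin{thm}[Irrationality]\label{thm2}
For every $c\geq 2$ there is a smooth projective $\BZ$-scheme $X$ with Zariski dense integral points, rational over $\BQ_p$ for every $p$, such that
\begin{enumerate}
\item[(a)] $X(\BQ)$ has at least $c$ classes for $R$-equivalence, and
\item[(b)] $A_0(X_\BQ)$ surjects onto $(\BZ/2)^{c-1}$.
\end{enumerate}
In particular $X_\BQ$ is not stably rational over $\BQ$.
\end{thm}

\subsection{Sign conditions}

Theorem \ref{thm1} comes from a general construction. Let $W$ be a smooth projective $\BZ$-scheme, and let $U\subset W$ be the complement of a divisor with strict normal crossings relative to $\BZ$. We call $S\subset U(\BR)$ a \emph{sign set} if it is a finite Boolean combination of sets $\{f>0\}$ with $f\in\CO(U)^\times$.

\begin{thm}[Realization of sign sets]\label{thm3}
For every sign set $S\subset U(\BR)$ there are a smooth projective $\BZ$-scheme $X$ and a morphism $\pi:X\to W$ such that $\pi(X(\BR))$ is the closure of $S$ in $W(\BR)$. Moreover, a point of $U(\BQ)$ lifts to $X(\BQ)$ if and only if it lies in $S$.
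\end{thm}

\subsection{The Hasse principle}

Poonen asked whether every nonempty smooth proper $\BZ$-scheme has a section, and Buzzard observed that the quadric of the $E_8$ lattice has none, because it has no real point \cite{MO1}. Dalawat then asked whether there is always a section when there are points over $\BR$ and over every $\BZ_p$ \cite{MO2}. We do not settle this question. We prove the following criterion for a negative answer.

\begin{thm}[Criterion for a counterexample]\label{thm4}
Let $Y$ be a smooth projective $\BZ$-scheme with $Y(\BZ_p)\neq\varnothing$ for all $p$. Suppose that some class in $\Br(Y)$ is nonzero at some point of $Y(\BR)$. Then there is a smooth projective $\BZ$-scheme which has points over $\BR$ and over every $\BZ_p$, but none over $\BZ$.
\end{thm}

\begin{rmk}\label{rmk0}
\begin{enumerate}
\item[(a)] The scheme $Y$ is allowed to have integral points. In that case $Y(\BR)$ must be disconnected, since $\Br(\BZ)=0$ and the value of a Brauer class is locally constant on $Y(\BR)$. Theorem \ref{thm1} shows that disconnectedness is possible. Its examples do not satisfy the hypothesis of Theorem \ref{thm4}, because of part (b).
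\item[(b)] For stacks the question is much easier. Let $Q\subset\BP^7_\BZ$ be the $E_8$ quadric, and let $\BZ/2$ act by the reflection in a root. The Deligne--Mumford stack $[Q/(\BZ/2)]$ is smooth and proper over $\BZ$. It has $\BZ_p$-points because $Q$ does, and real points because the twist of $Q_\BR$ by $\BC/\BR$ has signature $(7,1)$. It has no $\BZ$-point, since every $\BZ/2$-torsor over $\BZ$ is trivial and $Q(\BZ)=\varnothing$. Compare the stacky curves of Bhargava--Poonen \cite{BP}.
\end{enumerate}
\end{rmk}

\subsection{Background and earlier work}

\subsubsection{Classical examples}
The classical smooth projective $\BZ$-schemes are flag schemes and toric schemes, together with those obtained from them by products, projective bundles and smooth blow-ups. Each of them is rational over $\BR$ as soon as it has a real point, so its real locus is connected or empty. Real toric varieties already have complicated homology; for instance Choi--Park \cite{CP} found torsion of arbitrary odd order. Their fundamental groups, however, are subgroups of right-angled Coxeter groups \cite{DJ}. We know of no earlier smooth projective $\BZ$-scheme with disconnected real locus.

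\subsubsection{Universality theorems}
If bad primes are allowed, there are much more precise results on real loci, beginning with the theorem of Nash and Tognoli; see \cite[Chapter 14]{BCR}. Turning an inequality $f\geq 0$ into an equation by writing $f$ as a sum of squares is standard in real algebraic geometry, and encoding a complex by elementary constraints is in the spirit of Mn\"ev's theorem \cite{Mnev}. Approximation arguments give no control over the primes of bad reduction, and a sum of squares is singular modulo $2$. We replace sums of squares by the $E_8$ form, as in Buzzard's example.

\subsubsection{Idea of the proof of Theorem \ref{thm1}}
Let $q$ be the $E_8$ form. Over $\BR$ the equation $q(y)=f$ forces $f\geq0$, while over $\BZ_p$ it imposes no condition on $f$. On a natural compactification of $\{q\neq0\}$ the logarithmic form $\dlog q$ vanishes nowhere, even in characteristic $2$. Consequently the equation has a smooth projective model whenever $f$ is a unit on the complement of a relative normal crossings divisor. The model is again equipped with such a divisor, so the step can be repeated.

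It remains to separate two regions using only such units. This is impossible on $\BP^1$ with the sections $0,1,\infty$, since any two of the three real arcs touch. It is possible on $\overline{M}_{0,5}$, whose real locus is tiled by twelve pentagons \cite{Dev}, some pairs of which are disjoint. After subdividing $K$, we use one copy of $\overline{M}_{0,5}$ for each pair of nonadjacent vertices, and we recover $K$ by a partition of unity.

\section{Normal crossings pairs and the $E_8$ form}\label{sec1}

In this section we show that normal crossings compactifications over $\BZ$ survive the adjunction of two kinds of quadratic equations.

\subsection{Pairs}

\begin{defn}
A \emph{pair} $(W,D)$ consists of a smooth projective $\BZ$-scheme $W$ and a finite sum $D=\sum_a D_a$ of connected divisors, such that the intersection of any $k$ distinct $D_a$ is either empty or smooth over $\BZ$ of codimension $k$. Its \emph{interior} is $U=W\setminus D$, and a \emph{unit} of the pair is an element of $\CO(U)^\times$.

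A unit is \emph{simple} on an open subscheme $W^\circ\subset W$ if it is a regular function on $W^\circ$ and its zero scheme in $W^\circ$ is empty or smooth over $\BZ$.
\end{defn}

The interior is dense in every fiber of $W\to\Spec\BZ$, and a product of pairs is a pair. The sheaf $\Omega_W(\log D)$ of logarithmic $1$-forms relative to $\BZ$ is locally free. A unit $h$ has a divisor of the form $\sum m_aD_a$, and $\dlog h$ is a global section of $\Omega_W(\log D)$.

\begin{lem}\label{lem:blowup}
Let $h$ be a unit of a pair $(W,D)$. There is a finite sequence of blow-ups $\tau:\widetilde W\to W$ with the following properties.
\begin{enumerate}
\item[(a)] Each center is the intersection of two boundary components, along which $h$ has a zero and a pole respectively.
\item[(b)] With the reduced total transform $\widetilde D$, we obtain a pair $(\widetilde W,\widetilde D)$ with the same interior, and $\tau^*\Omega_W(\log D)=\Omega_{\widetilde W}(\log\widetilde D)$.
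\item[(c)] The unit $h$ extends to a morphism $\widetilde W\to\BP^1_\BZ$.
\end{enumerate}
\end{lem}

\begin{proof}
This is the usual principalization of monomial ideals (\emph{cf.}~\cite{Gow}); we recall the argument to make clear that it works over $\BZ$. In relative coordinates with $D_a=\{t_a=0\}$ and $D_b=\{t_b=0\}$, a chart of the blow-up of $D_a\cap D_b$ replaces $t_b$ by $t_b/t_a$. So (b) holds for any sequence of such blow-ups.

Call $(a,b)$ \emph{bad} if $m_a>0>m_b$ and $D_a\cap D_b\neq\varnothing$. Its \emph{type} is
\[
\big(\max(m_a,|m_b|),\ \min(m_a,|m_b|)\big),
\]
and we order types lexicographically. Blow up $D_a\cap D_b$ for a bad $(a,b)$ of maximal type. The strict transforms of $D_a$ and $D_b$ are disjoint, and $h$ has order $m_a+m_b$ along every exceptional component.

If this order is zero, no new bad couple appears. If it is positive, a new bad couple consists of an exceptional component and the strict transform of some $D_c$ for which $(a,c)$ was bad. Since $0<m_a+m_b<m_a$, its type is strictly smaller than the type of $(a,c)$. The negative case is symmetric. Hence each step removes one bad couple of maximal type and creates only couples of smaller type, so the process terminates. At the end the zeros and the poles of $h$ are disjoint, which is (c).
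\end{proof}

\begin{lem}\label{lem:level}
In the situation of Lemma \ref{lem:blowup}, assume that $\dlog h$ is a nowhere vanishing section of $\Omega_W(\log D)$. Then $h^{-1}(1)\subset\widetilde W$ is smooth over $\BZ$, and $\widetilde D$ restricts to a relative strict normal crossings divisor on it.
\end{lem}

\begin{proof}
Let $x\in h^{-1}(1)$. Choose relative \'etale coordinates $t_1,\dots,t_d$ near $x$ such that the components of $\widetilde D$ through $x$ are given by $t_1,\dots,t_k$. The function $h$ is invertible near $x$, and
\[
h\cdot\dlog h=\sum_{a\leq k}t_a\frac{\partial h}{\partial t_a}\,\dlog t_a+\sum_{a>k}\frac{\partial h}{\partial t_a}\,dt_a .
\]
By Lemma \ref{lem:blowup}(b) the left-hand side is nonzero at $x$. The first sum vanishes at $x$, so $\partial h/\partial t_a$ is nonzero at $x$ for some $a>k$. Therefore $t_1,\dots,t_k,h-1$ are part of a system of relative coordinates near $x$.
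\end{proof}

\subsection{The $E_8$ form}

Let $E\simeq\BZ^8$ be the $E_8$ lattice, with bilinear form $b$ and quadratic form $q(y)=b(y,y)/2$. We use the following standard facts \cite{Serre}.
\begin{enumerate}
\item[(i)] The form $q$ has integer coefficients and is positive definite, and $b$ is nondegenerate modulo every prime.
\item[(ii)] Over $\BF_p$ and over $\BQ_p$, the form $q$ splits off a hyperbolic plane.
\item[(iii)] Over $\BQ$, the form $q$ represents every positive number.
\end{enumerate}

Let $P$ be the blow-up of $\BP^8_\BZ$ at the origin of $\BA^8_\BZ$. It is a $\BP^1$-bundle over $\BP^7_\BZ$ with two disjoint sections, namely the exceptional divisor $\Delta_0$ and the hyperplane at infinity $\Delta_\infty$. Let $\Delta_q$ be the preimage of the quadric $\{q=0\}\subset\BP^7_\BZ$, and set
\[
\Delta=\Delta_0+\Delta_\infty+\Delta_q,\qquad V=P\setminus\Delta=\{y\in\BA^8_\BZ\mid q(y)\neq0\}.
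\]

\begin{lem}\label{lem:E8}
The divisor $\Delta$ makes $(P,\Delta)$ a pair, and $\dlog q$ is a nowhere vanishing section of $\Omega_P(\log\Delta)$.
\end{lem}

\begin{proof}
Over the chart $\{z_k=1\}$ of $\BP^7$ we write $y=tz$ with $t\in\BP^1$. Then $\Delta_0+\Delta_\infty$ is given by $t=0,\infty$, and $q(y)=t^2q(z)$.

We claim that $dq(z)$ is nonzero at every geometric point of the chart where $2q(z)=0$. This differential is the restriction of $b(z,-)$ to the hyperplane $\{y_k=0\}$, which together with $z$ spans the whole space. As $b(z,z)=2q(z)=0$, its vanishing would give $b(z,-)=0$, contradicting (i).

Applied at the points with $q(z)=0$, the claim shows that the quadric is smooth over $\BZ$. So $(P,\Delta)$ is a pair. Now consider
\[
\dlog q=2\dlog t+\dlog q(z).
\]
The form $\dlog t$ generates the logarithmic forms of $(\BP^1,0+\infty)$. Hence the first term shows that $\dlog q$ is nonzero at points of residue characteristic different from $2$. In residue characteristic $2$ the second term is nonzero: on $\Delta_q$ it has residue $1$, and away from $\Delta_q$ the claim applies.
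\end{proof}

\subsection{Adjoining equations}

\begin{prop}\label{prop:one}
Let $f,g$ be units of a pair $(W,D)$ with interior $U$.
\begin{enumerate}
\item[(a)] There is a pair $(W',D')$ with interior
\[
\{(x,y)\in U\times V\mid f(x)q(y)=g(x)\},
\]
such that the projection to $U$ extends to a morphism $W'\to W$.
\item[(b)] Suppose that $f$ and $g$ are simple on an open subscheme $W^\circ\supset U$, and that their zero schemes in $W^\circ$ have no common component. Then $W'$ contains
\[
\{(x,y)\in W^\circ\times V\mid f(x)q(y)=g(x)\}
\]
as an open subscheme.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the unit $h=fq/g$ of the product of $(W,D)$ and $(P,\Delta)$. The logarithmic cotangent bundle of the product is a direct sum, and the component of $\dlog h$ along $P$ is $\dlog q$. By Lemma \ref{lem:E8}, $\dlog h$ vanishes nowhere. Apply Lemmas \ref{lem:blowup} and \ref{lem:level}, and let $W'=h^{-1}(1)$ with the induced boundary. Its interior is the stated scheme, which is a family of smooth affine quadrics of dimension $7$ over $U$. The interior is dense in each fiber over $\Spec\BZ$, so these fibers are geometrically connected. This proves (a).

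For (b), we restrict the blow-ups to $W^\circ\times V$. There the zero divisor $\{f=0\}$ and the polar divisor $\{g=0\}$ of $h$ are smooth, reduced and transverse. The function $h$ has order zero along any exceptional divisor obtained by blowing up components of their intersection. So by Lemma \ref{lem:blowup}(a) and (c), the whole sequence restricts to the single blow-up of the ideal $(f,g)$. This blow-up is
\[
\{\,\nu fq=\mu g\,\}\subset W^\circ\times V\times\BP^1_{[\mu:\nu]},
\]
with $h=\mu/\nu$. Its fiber over $[1:1]$ is the scheme in (b).
\end{proof}

The next equation expresses the disjunction of two inequalities.

\begin{prop}\label{prop:two}
Let $f,f'$ be units of a pair $(W,D)$ which are simple on an open subscheme $W^\circ\supset U$. There is a pair $(W',D')$ with a morphism $W'\to W$ which contains
\[
W'^\circ=\{(x,y,y')\in W^\circ\times V\times V\mid f(x)q(y)+f'(x)q(y')=1\}
\]
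as an open subscheme, and whose interior is the part of $W'^\circ$ over $U$. The morphism $W'^\circ\to W^\circ$ is smooth. In particular, units which are simple on $W^\circ$ pull back to units which are simple on $W'^\circ$.
\end{prop}

\begin{proof}
Form the product of $(W,D)$ with $(\BP^1,0+1+\infty)$, and let $w$ be the coordinate on $\BP^1$. Apply Proposition \ref{prop:one} to the equation $fq(y)=w$ and the open subscheme $W^\circ\times\BA^1$. After eliminating $w$, the open subscheme it produces is $W^\circ\times V$.

Both $f'$ and $1-w=1-fq(y)$ are units of the new pair, and both are simple on $W^\circ\times V$. This is clear for $f'$. At a zero of $1-fq(y)$, the derivative in $y$ is $-f\,b(y,-)$, which is nonzero by (i). The two zero schemes have no common component, since the first is a union of fibers of $W^\circ\times V\to W^\circ$ and the second contains no such fiber. A second application of Proposition \ref{prop:one}, to the equation $f'q(y')=1-w$, gives $(W',D')$ and $W'^\circ$.

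At each point of $W'^\circ$ one of $f,f'$ is nonzero, and so one of the derivatives $f\,b(y,-)$ and $f'\,b(y',-)$ is nonzero. This proves smoothness over $W^\circ$.
\end{proof}

\section{Sign sets}\label{sec2}

We now iterate Proposition \ref{prop:two} to realize an arbitrary union of intersections of sign conditions. We keep track of an explicit open subscheme, which will be used in Section \ref{sec3}.

\subsection{The construction}\label{sec2.1}

Fix a pair $(W,D)$ with interior $U$, an open subscheme $W^\circ\supset U$, and finite sets $F_1,\dots,F_n$ of units which are simple on $W^\circ$. We assume $n\geq2$, and we set
\[
S_i=\{x\in W^\circ(\BR)\mid f(x)>0\text{ for all }f\in F_i\}.
\]
Let
\[
H=\{s\in\BA^n_\BZ\mid s_1+\dots+s_n=1\}\subset\BP^{n-1}_\BZ .
\]
Any $n$ of the $n+1$ linear forms $s_1,\dots,s_n,\sum_i s_i$ are a basis over $\BZ$. So their hyperplanes make $\BP^{n-1}_\BZ$ a pair, and each function $-s_i$ on $H$ is a unit which is simple on $H$.

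Starting from the product pair $W\times\BP^{n-1}$ and its open subscheme $W^\circ\times H$, we apply Proposition \ref{prop:two} to $(f,-s_i)$ for every $i$ and every $f\in F_i$ in turn. The last sentence of that proposition allows us to continue after each step. We obtain a smooth projective $\BZ$-scheme $X$ with a morphism $\pi:X\to W$, and an open subscheme $X^\circ\subset X$ which is dense in every fiber. The scheme $X^\circ$ is smooth over $W^\circ\times H$. It parameterizes the points $(x,s)\in W^\circ\times H$ together with vectors $y_{i,f},y'_{i,f}\in V$ satisfying
\begin{equation}\label{eq:main}
f(x)\,q(y_{i,f})-s_i\,q(y'_{i,f})=1,\qquad 1\leq i\leq n,\quad f\in F_i .
\end{equation}
Since $X_\BR$ is smooth and irreducible, $X^\circ(\BR)$ is dense in the manifold $X(\BR)$.

\subsection{Real and rational points}

Consider the open set
\[
\CR=\{(x,s)\in W^\circ(\BR)\times H(\BR)\mid \text{for each $i$, either $s_i<0$ or $x\in S_i$}\}.
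\]

\begin{prop}\label{prop:points}
With the notation above, we have the following.
\begin{enumerate}
\item[(a)] The projection maps $X^\circ(\BR)$ onto $\CR$. This map is open, has connected fibers, and admits a continuous section.
\item[(b)] Over a rational point of $\CR$, the rational points of the fiber of $X^\circ$ are dense in its real points.
\item[(c)] For $k=\BF_p$ or $\BQ_p$, the function field of $X_k$ is purely transcendental over that of $W_k$.
\end{enumerate}
\end{prop}

\begin{proof}
The equations \eqref{eq:main} involve disjoint sets of vector variables, so we may treat them one at a time. For real numbers $f,f'$, the solutions of $fq(y)+f'q(y')=1$ with $y,y'\neq0$ form a space homeomorphic to
\[
S^7\times S^7\times\{(a,a')\in\BR_{>0}^2\mid fa+f'a'=1\}.
\]
The last factor is convex, and it is nonempty exactly when $\max(f,f')>0$. This identifies the image with $\CR$ and shows that the fibers are connected. The map is open because it is a submersion.

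To construct a section, suppose that $m=\max(f,f')$ is positive. Write $t_+=\max(t,0)$, and put
\[
\delta=\frac{m^2}{2(|f|+|f'|)},\qquad a_0=f_++\delta,\qquad a_0'=f'_++\delta .
\]
Then $N=fa_0+f'a_0'\geq m^2/2>0$. Fix $e\in E$ with $q(e)=1$. The vectors $y=\sqrt{a_0/N}\,e$ and $y'=\sqrt{a_0'/N}\,e$ solve the equation, and they depend continuously on $(f,f')$. This proves (a).

If $f,f'$ are rational with $\max(f,f')>0$, the convex set above contains a rational point, and so the affine quadric $fq(y)+f'q(y')=1$ has a rational point by (iii). It is smooth, so projection from this point shows that it is rational over $\BQ$ and that its rational points are dense in its real points. This proves (b).

For (c), we use (ii) to write $q=y_1y_2+q'(y_3,\dots,y_8)$ over $k$. Each $f\in F_i$ is nonzero in $k(W)$, so each equation \eqref{eq:main} can be solved for the first coordinate of $y_{i,f}$.
\end{proof}

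\subsection{Proof of Theorem \ref{thm3}}

We first note that in the setting of Section \ref{sec2.1},
\begin{equation}\label{eq:image}
\pi(X(\BR))=\overline{S_1}\cup\dots\cup\overline{S_n}\subset W(\BR).
\end{equation}
Indeed, if $(x,s)\in\CR$ then some $s_i$ is positive, so $x\in S_i$. Conversely, let $p_i\in H(\BZ)$ be the point with $s_i=n$ and all other coordinates equal to $-1$. Then $(x,p_i)\in\CR$ for every $x\in S_i$. Hence $\pi(X^\circ(\BR))=\bigcup_i S_i$, and \eqref{eq:image} follows because $X^\circ(\BR)$ is dense in the compact space $X(\BR)$.

Now let $S$ be a sign set, and take $W^\circ=U$. Every unit is simple on $U$, and the complement of $\{f>0\}$ in $U(\BR)$ is $\{-f>0\}$. So we can write $S=S_1\cup\dots\cup S_n$ for suitable $F_i$, repeating a term if necessary to have $n\geq2$. The first assertion of the theorem is \eqref{eq:image}. The set $S$ is closed in $U(\BR)$, so a point of $U(\BQ)$ which lifts to $X(\BQ)$ lies in $S$. A rational point $x\in S_i$ lifts by Proposition \ref{prop:points}(b), applied to $(x,p_i)$. \qed

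\section{Simplicial complexes}\label{sec3}

In this section we choose the sign conditions so that the real locus reflects a given complex, and we prove Theorems \ref{thm1} and \ref{thm2}.

\subsection{Two disjoint cells}

Let $u,v$ be the coordinates on $\BP^1_\BZ\times\BP^1_\BZ$, and let $M$ be the blow-up along the three disjoint sections $(0,0)$, $(1,1)$, $(\infty,\infty)$. This is $\overline{M}_{0,5}$. We make it a pair using the three exceptional curves and the strict transforms of
\[
u=0,1,\infty,\qquad v=0,1,\infty,\qquad u=v.
\]
It contains the open subscheme $M^\circ=\BA^2_\BZ\setminus\{(0,0),(1,1)\}$, on which the units in
\[
F^+=\{u,\ v-u,\ 1-v\},\qquad F^-=\{u-1,\ -v\}
\]
are simple. They cut out a triangle and a quadrant in $M^\circ(\BR)$:
\[
T^+=\{0<u<v<1\},\qquad T^-=\{u>1,\ v<0\}.
\]

\begin{lem}\label{lem:cells}
The closures of $T^+$ and $T^-$ in $M(\BR)$ are disjoint. There is a path $\gamma:[-1,1]\to M^\circ(\BR)$ with $\gamma(1)\in T^+$ and $\gamma(-1)\in T^-$.
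\end{lem}

\begin{proof}
It suffices to compare the closures in $\BP^1(\BR)\times\BP^1(\BR)$. They are $\{0\leq u\leq v\leq1\}$ and $[1,\infty]\times[-\infty,0]$. A common point would have $u=1$ and $v=0$, contradicting $u\leq v$. For $\gamma$ we take the segment from $(2,-1)$ to $(1/3,2/3)$. It lies on the line $u+v=1$, which avoids $(0,0)$ and $(1,1)$.
\end{proof}

\begin{rmk}\label{rmk:30}
This already gives a disconnected example. By four applications of Proposition \ref{prop:one}(a), the equations
\[
q(y_1)=u,\qquad q(y_2)=1-v,\qquad q(y_3)=v(1-u),\qquad q(y_4)=v(v-u)
\]
over the interior of $M$ define the interior of a pair of relative dimension $30$. The four right-hand sides are all positive exactly on $T^+\cup T^-$, and the real fibers are products of four $7$-spheres. By Lemma \ref{lem:cells}, the real locus of the compactification has exactly two components.
\end{rmk}

\subsection{Proof of Theorem \ref{thm1}}

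If $K$ is a point we take $X=\BP^1_\BZ$. Otherwise we replace $K$ by its barycentric subdivision. Then $K$ has vertices $1,\dots,n$ with $n\geq2$, and a set of vertices spans a simplex if and only if its elements are pairwise adjacent. We realize $|K|$ as the set of $\lambda\in\BR^n_{\geq0}$ with $\sum_i\lambda_i=1$ whose support spans a simplex.

\subsubsection{The scheme $X$}

Let $\mathcal{N}$ be the set of couples $e=(i,j)$ of nonadjacent vertices with $i<j$. We set
\[
W=\prod_{e\in\mathcal N}M,\qquad W^\circ=\prod_{e\in\mathcal N}M^\circ ,
\]
and we write $x=(x_e)$ for a point of $W$. For each $e=(i,j)$, we put the pullbacks of $F^+$ from the factor $e$ into $F_i$, and the pullbacks of $F^-$ from the same factor into $F_j$. Thus $x\in S_i$ means that $x_e\in T^+$ for all $e=(i,j)$ and $x_e\in T^-$ for all $e=(j,i)$. By Lemma \ref{lem:cells},
\begin{equation}\label{eq:disjoint}
\overline{S_i}\cap\overline{S_j}=\varnothing\qquad\text{for }(i,j)\in\mathcal N .
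\end{equation}

Let $X$ be the scheme of Section \ref{sec2.1}. Since $W$ is rational over every field, part (c) of the theorem follows from Proposition \ref{prop:points}(c). The set $\CR$ is open in a real affine space, so its rational points are dense. By Proposition \ref{prop:points}(a) and (b), every nonempty open subset of $X^\circ(\BR)$ contains a rational point. This proves part (b). It remains to prove part (a).

\subsubsection{The map $r$}

By \eqref{eq:disjoint}, there are open neighborhoods $O_i$ of the compact sets $\overline{S_i}$ in $W(\BR)$ with $O_i\cap O_j=\varnothing$ for all $(i,j)\in\mathcal N$. Hence
\begin{equation}\label{eq:simplex}
\text{for each $x\in\textstyle\bigcup_iO_i$, the set $\{i\mid x\in O_i\}$ spans a simplex of $K$.}
\end{equation}
By \eqref{eq:image}, the sets $\pi^{-1}(O_i)$ cover $X(\BR)$. Let $(r_1,\dots,r_n)$ be a partition of unity subordinate to this cover. By \eqref{eq:simplex} it defines a continuous map
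\[
r=(r_1,\dots,r_n):X(\BR)\to|K|.
\]

\subsubsection{The map $\sigma$}

Fix $0<\varepsilon<1/n$. For $\lambda\in|K|$ we define $s(\lambda)\in H(\BR)$ and $x(\lambda)\in W^\circ(\BR)$ by
\[
s_i(\lambda)=\frac{\lambda_i-\varepsilon}{1-n\varepsilon},\qquad
x_{(i,j)}(\lambda)=\gamma\left(\frac{\min(\lambda_i,\varepsilon)-\min(\lambda_j,\varepsilon)}{\varepsilon}\right).
\]
Suppose that $s_i(\lambda)\geq0$, that is, $\lambda_i\geq\varepsilon$. Then $\lambda_j=0$ for every $j\neq i$ which is not adjacent to $i$. So the argument of $\gamma$ is $1$ for every $e=(i,j)$ and $-1$ for every $e=(j,i)$. We conclude that
\begin{equation}\label{eq:active}
\lambda_i\geq\varepsilon\quad\Longrightarrow\quad x(\lambda)\in S_i ,
\end{equation}
and therefore $(x(\lambda),s(\lambda))\in\CR$. Composing with the section of Proposition \ref{prop:points}(a) gives a continuous map $\sigma:|K|\to X(\BR)$ with $\pi(\sigma(\lambda))=x(\lambda)$.

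To compare $r\circ\sigma$ with the identity, define $\rho:|K|\to|K|$ by
\[
\rho_i(\lambda)=\frac{(\lambda_i-\varepsilon)_+}{\sum_j(\lambda_j-\varepsilon)_+}.
\]
The denominator is positive since $\varepsilon<1/n$. The support of $\rho(\lambda)$ is contained in that of $\lambda$, so the linear homotopy from $\rho$ to the identity stays in $|K|$. By \eqref{eq:active} and the definition of $r$, the supports of $\rho(\lambda)$ and of $r(\sigma(\lambda))$ are both contained in $\{i\mid x(\lambda)\in O_i\}$. So by \eqref{eq:simplex} the linear homotopy from $\rho$ to $r\circ\sigma$ also stays in $|K|$. Hence $r\circ\sigma$ is homotopic to the identity.

\subsubsection{Connected components}

It follows that $\sigma$ is injective and $r$ is surjective on connected components. To finish, we show that $X(\BR)$ has no more components than $|K|$. We use twice that an open continuous surjection with connected fibers is bijective on connected components.

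Since $X^\circ(\BR)$ is dense, $X(\BR)$ has no more components than $X^\circ(\BR)$. By Proposition \ref{prop:points}(a), the latter has as many components as $\CR$. The projection $\CR\to H(\BR)$ is open, and its image is
\[
B=\big\{s\in H(\BR)\ \big|\ \{i\mid s_i\geq0\}\text{ spans a simplex of }K\big\}.
\]
Each fiber over $B$ is a product of copies of $T^+$, $T^-$ and $M^\circ(\BR)$, all of which are connected. So $\CR$ has as many components as $B$.

The set $B$ is covered by the subsets $B_i=\{s\in B\mid s_i>0\}$. Along the segment from a point of $B_i$ to $p_i$, the coordinate $s_i$ stays positive and every negative coordinate stays negative. Thus $B_i$ is star-shaped, hence connected. If $i$ and $j$ are adjacent, then $B_i\cap B_j$ contains the point with $s_i=s_j=(n-1)/2$ and all other coordinates equal to $-1$. Therefore $B$ has no more components than $|K|$. This completes the proof. \qed

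\subsection{Proof of Theorem \ref{thm2}}

Apply Theorem \ref{thm1} to a set $K$ of $c$ points. Then $X(\BR)$ has $c$ components, each containing a rational point. The rational points are Zariski dense, since they are dense in the nonempty real locus of a smooth variety.

A morphism $\BP^1_\BQ\to X_\BQ$ sends the circle $\BP^1(\BR)$ into a single component. Hence $R$-equivalent rational points lie in the same component, which gives (a).

Counting modulo $2$ the real points of a zero-cycle in each component defines a homomorphism $\mathrm{CH}_0(X_\BR)\to(\BZ/2)^c$; see \cite{CTI}. The image of $A_0(X_\BQ)$ lies in the subgroup of vectors with sum zero. Differences of rational points generate this subgroup, which gives (b). Finally, $A_0$ vanishes for a smooth projective variety which is stably rational over its field of definition, by the projective bundle formula and birational invariance \cite[Example 16.1.11]{Ful}. \qed

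\section{Brauer classes and the Hasse principle}\label{sec4}

In this section we prove Theorem \ref{thm4}. Here the real points are selected by the signature of a quadratic bundle instead of the sign of a unit.

\subsection{A quadratic bundle}

Let $Y$ be a smooth projective $\BZ$-scheme and let $\alpha\in\Br(Y)$. By Gabber's theorem \cite{dJ}, every torsion class in $H^2_{\text{\'et}}(-,\mathbb{G}_m)$ of a scheme with an ample line bundle is represented by an Azumaya algebra. Let $\CA$ represent $\alpha$, and let $d$ be its degree. The pairing $(a,a')\mapsto\operatorname{Trd}(aa')$ on $\CA$ is symmetric and perfect. Its tensor product with $q$ is a quadratic form on $\CA\otimes_\BZ E$ whose polar form is perfect. We set
\[
\mathcal{V}=(\CA\otimes_\BZ E)\perp(\CO_Y\otimes_\BZ E)^{\perp d},\qquad \operatorname{rk}\mathcal V=2m=8d^2+8d .
\]

\begin{lem}\label{lem:signature}
At a point $y\in Y(\BR)$, the Witt index of $\mathcal V_y$ is $m-8d$ if $\alpha(y)=0$, and $m$ if $\alpha(y)\neq0$.
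\end{lem}

\begin{proof}
The algebra $\CA_y$ is $M_d(\BR)$ in the first case and $M_{d/2}(\BH)$ in the second. The trace form is positive definite on the self-adjoint matrices and negative definite on the skew-adjoint ones. These subspaces have dimensions $d(d+1)/2$ and $d(d-1)/2$ in the first case, and the dimensions are exchanged in the second. So the trace form has signature $d$ or $-d$, and $\mathcal V_y$ has signature $16d$ or $0$ accordingly.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

Let $\alpha$ be a class as in the theorem, and let $X\to Y$ be the scheme of totally isotropic subbundles of $\mathcal V$ of rank $m-1$. It is smooth and projective over $Y$ with geometrically connected fibers, so $X$ is a smooth projective $\BZ$-scheme.

A nonsingular quadratic form of rank $2m$ over a finite field has Witt index at least $m-1$. Hence every point of $Y(\BF_p)$ lifts to $X(\BF_p)$, and $X(\BZ_p)\neq\varnothing$ by Hensel's lemma. By Lemma \ref{lem:signature}, a point $y\in Y(\BR)$ lifts to $X(\BR)$ if and only if $\alpha(y)\neq0$. So $X(\BR)\neq\varnothing$ by hypothesis.

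Suppose that $X$ has a $\BZ$-point, with image $y\in Y(\BZ)$. Since $\Br(\BZ)=0$, the class $\alpha$ vanishes at the real point underlying $y$. But this real point lifts to $X(\BR)$, which is a contradiction. \qed

\section{Questions}

\subsection{Components without integral points}

In the examples of Theorem \ref{thm1}, every real component contains integral points.

\begin{question}
Is there a smooth projective $\BZ$-scheme with a real component containing no integral point? Can a class in its Brauer group be nonzero on such a component?
\end{question}

By Theorem \ref{thm4}, an everywhere locally soluble example for the second question would answer Dalawat's question in the negative.

\subsection{Dimension and homotopy type}

The dimension of our schemes grows with $K$, and we have not tried to lower the dimension $30$ of Remark \ref{rmk:30}.

\begin{question}
What is the smallest relative dimension of a smooth projective $\BZ$-scheme with disconnected real locus? Is the number of real components bounded in each dimension?
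\end{question}

Finally, Theorem \ref{thm1} realizes $K$ as a retract, and does not control the rest of the homotopy type.

\begin{question}
Is every finitely presented group isomorphic to the fundamental group of a real component of a smooth projective $\BZ$-scheme?
\end{question}

\end{document}
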